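\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\calH}{\mathcal H}
\newcommand{\calM}{\mathcal M}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\One}{\mathbf 1}
\newcommand{\ep}{\epsilon}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[The Poisson range for lengths of saddle connections]{The Poisson range for lengths of saddle connections\\ in all strata of large genus}
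\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how far the saddle connection length spectrum of a random translation surface of genus $g$ remains Poisson. In every stratum, including the minimal one, the whole spectrum below $g^{-2/3-\delta}$ is close to a Poisson process in total variation, and the exponent $2/3$ is optimal. For zeros of bounded order, the approximation holds up to length $L$ if and only if $L=o(g^{-2/3})$. For holonomy vectors, it holds in every stratum if and only if $L=o(g^{-3/4})$.
\end{abstract}

\maketitle

\section{Introduction}

On a random translation surface of area one and large genus $g$, the shortest saddle connections have length about $1/g$. Masur--Rafi--Randecker \cite[Theorem 1.1]{MRR} proved that, in the principal stratum, the numbers of saddle connections with lengths in finitely many disjoint intervals $[a_i/g,b_i/g]$, with $a_i,b_i$ fixed, converge to independent Poisson variables of means $8\pi(b_i^2-a_i^2)$. This describes a bounded number of saddle connections, and the proof needs them to join distinct zeros. Here we treat all strata, and we find the scale at which the Poisson description ends.

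Let $\calH=\calH_g(m_1,\dots,m_n)$, with $m_i\ge1$, be any stratum of unit-area translation surfaces, with its Masur--Veech probability measure. Put
\[
N=\sum_i(m_i+1)=2g-2+n,\qquad\text{so that}\qquad 2g-1\le N\le 4g-4 .
\]
Let $\Lambda_T$ be the multiset of the numbers $N|\gamma|\le T$, where $\gamma$ runs over the unoriented saddle connections. Let $\Pi_T$ be the Poisson process on $[0,T]$ with intensity $\pi t\,dt$. We write $\dtv$ for the total variation distance between laws.

\begin{theorem}\label{thm:main}
For all sufficiently large $g$, every stratum of genus $g$ and every $T\ge1$, the following hold.
\begin{enumerate}
\item[(a)] If $\delta>0$ and $T\le g^{1/3-\delta}$, then $\dtv(\Lambda_T,\Pi_T)\le C_\delta\,(T/g^{1/3})^{1/2}$.
\item[(b)] If all zeros have order at most $m_*$, then $\dtv(\Lambda_T,\Pi_T)\le C_{m_*}(T/g^{1/3})^{1/2}$.
\item[(c)] There is an absolute constant $c>0$ such that $\dtv(\Lambda_T,\Pi_T)\ge c\min\{1,(T/g^{1/3})^6\}$.
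\end{enumerate}
In particular, in the principal stratum, $\dtv(\Lambda_T,\Pi_T)\to0$ if and only if $T=o(g^{1/3})$.
\end{theorem}

For fixed $T$, part (a) gives the theorem of Masur--Rafi--Randecker in every stratum, with error $O(g^{-1/6})$ and with means
\[
\lambda_{[a,b]}=\frac\pi2\Big(\frac Ng\Big)^2(b^2-a^2).
\]
In $\calH_g(2g-2)$ the limiting mean is $2\pi(b^2-a^2)$, which answers \cite[Question 1.4]{MRR}. For growing $T$, the theorem describes the joint law of nearly $g^{2/3}$ lengths.

The threshold comes from plane geometry. The six distances between four points in the plane satisfy a polynomial equation, and flat quadrilaterals first appear at length $g^{-2/3}$. Flat triangles appear earlier, at length $g^{-3/4}$, but their side lengths satisfy no equation and cannot be detected.

\subsection*{Holonomy vectors and connected components}
Triangles become visible once directions are recorded. Let $\vec\Lambda_T$ be the multiset of the vectors $N\int_\gamma\omega$ in the upper half of the disk of radius $T$. Let $\vec\Pi_T$ be the Poisson process on this half-disk whose intensity is Lebesgue measure.

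\begin{theorem}\label{thm:holonomy}
There are absolute constants $c,C>0$ such that, for all sufficiently large $g$, every stratum of genus $g$ and every $T\ge1$,
\[
c\min\{1,(T/g^{1/4})^4\}\le\dtv(\vec\Lambda_T,\vec\Pi_T)\le C\,(T/g^{1/4})^{1/2}.
\]
\end{theorem}

\begin{theorem}\label{thm:components}
The upper bounds in Theorems \ref{thm:main} and \ref{thm:holonomy} also hold on every non-hyperelliptic connected component of a stratum.
\end{theorem}

\subsection*{History and tools}
The model for these results is the theorem of Mirzakhani--Petri \cite{MP} on hyperbolic surfaces. Besides the principal stratum, \cite{MRR} covers strata whose zeros have one fixed order and strata with few non-simple zeros. Fu--Sanchez \cite{FS} extended those results to holonomy vectors in bounded windows. Zhang \cite{Zhang} studied closed saddle connections at zeros of bounded order, and Bowen--Rafi--Vallejos \cite{BRV} studied the local limit at a random point.

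Cao and Martinez de la Rosa \cite{CM} proved a Poisson limit for clusters of $q$ zeros at scale $g^{-q/(2q-2)}$, when the non-simple zeros have bounded total order. In those strata, their cases $q=3,4$ already produce the triangles and quadrilaterals behind our lower bounds. The Poisson limits in \cite{MRR,FS,CM} concern windows with a bounded expected number of points.

Our main input is Aggarwal's volume asymptotics \cite{Agg20}. Lemma \ref{lem:collapse} is a form of the formulas of Eskin--Masur--Zorich \cite{EMZ}. The Siegel--Veech asymptotics in Proposition \ref{prop:first} are due to Zorich (appendix to \cite{Agg20}), Aggarwal \cite{Agg19} and Randecker \cite{Ran}; we include proofs of the versions we need. Second moments in fixed genus were studied in \cite{ACM}.

We replace the method of moments by resampling. When the imaginary parts of the periods are fixed, the real parts range over convex cones, as in Veech's zippered rectangles \cite{Veech}; see also \cite{MW}. We regard these as cones of flows on a directed graph. Sending flow around a cycle changes one short saddle connection and leaves the others alone, whether or not it is a loop. The graph is dual to a triangulation by empty rectangles, in the spirit of \cite{Gue}. To find short cycles we cut the surface and compare volumes, an idea used by Mirzakhani \cite{Mir} for hyperbolic surfaces and by Budzinski--Chapuy--Louf \cite{BCL} for random triangulations.

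\subsection*{Further questions and remarks}
For zeros of unbounded order, we obtain the optimal exponent for lengths but not the exact threshold.

\begin{question}
Does $T=o(g^{1/3})$ imply $\dtv(\Lambda_T,\Pi_T)\to0$ uniformly over all strata?
\end{question}

We do not claim that the power $1/2$ in the upper bounds is optimal. Theorem \ref{thm:main}(c) concerns the whole spectrum; the count in a single interval may stay Poisson much further.

\subsection*{Outline of the paper}
Sections \ref{sec:prob} and \ref{sec:strata} contain the probabilistic and geometric background. In Section \ref{sec:collapse} we estimate first and second moments, and in Section \ref{sec:clusters} we deduce that the number of short saddle connections is concentrated. Section \ref{sec:generic} provides the short cycles, which are used for resampling in Section \ref{sec:resampling}. The upper bounds of Theorem \ref{thm:main} are proved in Section \ref{sec:spectrum}, the lower bound in Section \ref{sec:lower}, and the variations in Section \ref{sec:variations}.

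Throughout, $g$ is large. Constants do not depend on $g$, $T$ or the stratum, apart from the stated dependence on $\delta$ and $m_*$.

\section{Tools for Poisson approximation}\label{sec:prob}

Suppose that each of $K$ independent points is kept with probability $q$ and has law $\nu$ when kept. By the standard bounds for binomial and Poisson variables \cite{BHJ}, the distance from the resulting process to the Poisson process of intensity $\lambda\nu$ is at most
\begin{equation}\label{eq:binomial}
q+|Kq-\lambda|/\sqrt\lambda .
\end{equation}

Next, let $\nu$ be the uniform law on a product of any number of factors, each of which is $[0,\ep]$, $[0,\ep]^2$, or a half of $[0,\ep]^2$ cut off by a diagonal. The Cheeger constant of a product is at least an absolute constant times the least Cheeger constant of a factor \cite{BH}. Hence every Lipschitz function $f$ satisfies
\begin{equation}\label{eq:cheeger}
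\int\Big|f-\int f\,d\nu\Big|\,d\nu\le C\ep\int|\nabla f|\,d\nu .
\end{equation}

The following lemma will hide the triangles.

\begin{lemma}\label{lem:hide}
Let $\Pi$ be a Poisson process on $[0,r]$ of intensity $\lambda\nu$, where $\nu=2t\,dt/r^2$ and $\lambda\ge1$. Let $v_1,w_1,\dots,v_M,w_M\in\CC$ be random vectors of length at most $2L$, where $L\ge r$. Assume that, for every set $J$ of indices, $(v_i,w_i)_{i\in J}$ has density at most $(C_0/L^4)^{|J|}$. Form $\xi\subset[0,r]$ by choosing for each $i$, in any manner, a sign and some of the numbers $|v_i|,|w_i|,|v_i\pm w_i|$. If $\xi$ is independent of $\Pi$, then
\[
\dtv(\Pi+\xi,\Pi)\le C\big(M/\sqrt\lambda\big)^{1/2},
\]
where $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
We may assume that $r=1$ and that $\theta=M/\sqrt\lambda$ is small and positive. If $v,w$ are independent and uniform in the unit disk, then $(|v|,|w|,|v\pm w|)$ has density $1/(4\pi\Delta)$ with respect to $\nu^3$ on $[0,1]^3$, where $\Delta$ is the area of the triangle. Delete from $\xi$ the complete triples with $\Delta<1/\lambda$. This changes $\xi$ with probability $O(M/\lambda)$.

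Now one index contributes one, two or three points with densities dominated by functions of $L^2$ norm $O(1)$, $O(1)$ and $O(\sqrt\lambda)$. By hypothesis, these bounds multiply over distinct indices. So the $k$-th factorial moment density $\rho_k$ of $\xi$ with respect to $\nu^k$ satisfies, for every $z>0$,
\[
\frac{\|\rho_k\|_2}{k!}\le z^{-k}\big(1+Cz+Cz^2+C\sqrt\lambda z^3\big)^M\le z^{-k}\exp\big(CMz+CM\sqrt\lambda z^2\big).
\]
With $z^2=k/(\theta\lambda)$ this is at most $(C\theta\lambda/k)^{k/2}$.

Let $F$ be the density of the law of $\Pi+\xi$ with respect to that of $\Pi$. For bounded $u$,
\[
\EE\Big[F(\Pi)\,e^{-\lambda\int u\,d\nu}\prod_{t\in\Pi}(1+u(t))\Big]=\EE\prod_{t\in\xi}(1+u(t))=\sum_k\frac1{k!}\int\rho_k\,u^{\otimes k}\,d\nu^k .
\]
Thus the chaos expansion of $F$ has kernels $\rho_k/(k!\lambda^k)$. Its isometry property \cite[Chapter 18]{LP} gives
\[
\EE(F-1)^2=\sum_{k\ge1}\frac{\|\rho_k\|_2^2}{k!\,\lambda^k}\le\sum_{k\ge1}(C\theta)^k=O(\theta).\qedhere
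\]
\end{proof}

\section{Strata, rectangles and flows}\label{sec:strata}

Let $\Sigma$ be the set of zeros of a translation surface $X$. The horizontal separatrices cut a neighbourhood of $\Sigma$ into $N$ upper and $N$ lower \emph{sectors} of angle $\pi$. We call the $2N$ vertical separatrices \emph{prongs}, and the angles between consecutive prongs \emph{fans}.

Let $\calM$ be the space of connected surfaces of any area with the given orders and with labelled zeros and sectors. It has complex dimension $N+1$. Let $\mu$ be Lebesgue measure in integral period coordinates, and let $A$ be the area. Aggarwal \cite[Theorem 1.4]{Agg20} proved that $\Vol(\calH)\prod(m_i+1)=4+O(1/g)$, uniformly over all strata. Hence
\begin{equation}\label{eq:Z}
Z(\calM):=\int_\calM e^{-A}\,d\mu=\frac{N!}2\Vol(\calH)\prod(m_i+1)=2\,N!\,\big(1+O(1/g)\big).
\end{equation}
Auxiliary surfaces may have marked points, treated as zeros of order $0$. These do not change $\Vol$, so \eqref{eq:Z} still holds, and $Z\le C\,N!$ in every genus.

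We work with the $\mathrm{SL}_2(\RR)$-invariant probability measure $\PP=e^{-A}\mu/Z$. Under it, $A$ has the Gamma law with mean and variance $N+1$, and $X/\sqrt A$ has the Masur--Veech law. Thus $\Lambda_T$ consists of the numbers $N|\gamma|/\sqrt A\le T$.

Independence, rank and span of saddle connections refer to $H_1(X,\Sigma)$. ``Disjoint'' means disjoint away from $\Sigma$. The relations in a disjoint family are generated by the boundaries of its complementary components. An independent subfamily extends to an integral basis, and the members in its span have coefficients $0,\pm1$. If the family has $k$ members and rank $r<k$, then the complement has $k-r+1$ components. If moreover no two members are homologous, each component has at least three sides. Therefore
\begin{equation}\label{eq:rank}
k\le\max\{r,3r-3\}\quad\text{for disjoint, pairwise non-homologous saddle connections.}
\end{equation}
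Almost surely, parallel saddle connections are homologous. The \emph{multiplicity} of $\gamma$ is the number of saddle connections parallel to it, including itself.

Consider the surfaces with a disjoint family $\gamma$ of prescribed holonomies and prescribed positions at the zeros. Their \emph{mass} is the integral of $e^{-A}$ against Lebesgue measure on $H^1(X,\Sigma\cup\gamma;\CC)$. The same definition applies to each component of $X$ cut along $\gamma$, and masses multiply over components. Summing over positions and dividing by $Z$ gives the \emph{density} of the expected number of such families, as a function of the holonomies of a maximal independent subfamily. Densities are $\mathrm{SL}_2(\RR)$-invariant.

Let $\tau$ be a union of initial segments of prongs, of total length $h$, and suppose that the horizontal flow is minimal. Extend the horizontal separatrices, and the leaves through the free ends of $\tau$, until they hit $\tau$. This cuts $X$ into rectangles of total height $h$. We call the labelled gluing pattern, together with the heights, the \emph{diagram}.

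Define a directed graph $\Gamma$ whose vertices are the horizontal sides of the rectangles. Each rectangle gives an arc from its bottom to its top, whose \emph{cost} is its height. Each horizontal segment just drawn gives an arc of cost $0$, from the top side containing it to the bottom side containing it. The horizontal lengths form a positive circulation on $\Gamma$ of total cost $A$. Conversely, each positive circulation gives one surface with the same diagram. Since $X\setminus(\Sigma\cup\tau)$ retracts to $\Gamma$, duality identifies integral circulations with $H^1(X,\Sigma\cup\tau;\ZZ)$. So $\mu$ is the product of Lebesgue measure on the heights and Lebesgue measure on the circulations.

\begin{lemma}\label{lem:flows}
Let $\Gamma$ be strongly connected, with total cost $h$ and with positive cost on each directed cycle. For a function $b$ on the vertices with sum zero, let $V(b)$ be the integral of $e^{-\mathrm{cost}}$ over the positive flows with net outflow $b$.
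\begin{enumerate}
\item[(a)] $V$ is log-concave. If a directed path of cost $c$ leads from $\alpha$ to $\beta$, then $V(b+t\One_\alpha-t\One_\beta)\ge e^{-tc}V(b)$ for $t\ge0$. In particular, $|\log V(b)-\log V(0)|\le h|b|_1$.
\end{enumerate}
Give the positive circulations the law proportional to $e^{-\mathrm{cost}}$. Let $u_1,\dots,u_r$ be independent integral linear forms that are positive on them.
\begin{enumerate}
\item[(b)] $\PP(u_j\le t_j\text{ for all }j)\le\prod_j ht_j$.
\item[(c)] $\PP(u\in t\Omega)\le e^{rh\ep}\,t^r\,\PP(u\in\Omega)$ for Borel sets $\Omega\subset(0,\ep]^r$ and $0<t<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Log-concavity is Pr\'ekopa's theorem on marginals \cite{Pre}. For the inequality, add $t$ units of flow along the path. Simple paths have cost at most $h$.

(b) Simple directed cycles span the circulations, so there are such cycles $w_1,\dots,w_r$ with $|\det(u_j(w_i))|\ge1$. Let $E$ be the event. Then $\PP(E+\sum s_iw_i)\ge e^{-h\sum s_i}\PP(E)$ for $s_i\ge0$. Integrate over $s$. The left side gives at most $\prod t_j$, and the right side gives $h^{-r}\PP(E)$.

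(c) Let $f$ be the density of $u$. Write a positive circulation with value $u$ as a nonnegative combination of simple cycles, and drop the cycles on which all $u_j$ vanish. The remaining coefficients have sum at most $|u|_1$. Translation by $1-t$ times the resulting circulation shows that $f(u)\ge e^{-h|u|_1}f(tu)$.
\end{proof}

\section{Collapsing and Siegel--Veech constants}\label{sec:collapse}

Let $Q$ be a component of a surface cut along horizontal saddle connections. Suppose that each boundary component has a corner of angle greater than $\pi$. Shrinking the boundary components to points gives the combinatorial data of a space $\calM'$ of closed surfaces, possibly with marked points. Each boundary segment merges two sectors. So if $k$ saddle connections are cut and the surface stays connected, then $N$ drops to $N-k$.

\begin{lemma}\label{lem:collapse}
Fix the interior zeros, the boundary combinatorics and the boundary lengths. The surfaces $Q$ without interior horizontal saddle connections have mass $Z(\calM')$.
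\end{lemma}

\begin{proof}
Let $\tau$ have length $h$ on one upward prong, and restrict to those $Q$ on which $\tau$ does not hit the boundary. The horizontal flow is minimal, so $Q$ has a diagram. Leave the boundary segments out of $\Gamma$. The horizontal lengths then form a flow whose net outflow $b$ is prescribed, with $|b|_1\le|\partial Q|$.

The graph $\Gamma$ is strongly connected. Indeed, along either side of $\tau$, each rectangle leads to the next one above it. So the rectangles reachable from a given one occupy a top interval on each side of $\tau$. The two intervals have the same length. They are therefore equal and invariant under the first return map, and by minimality they are all of $\tau$.

A strongly connected graph carries positive flows with any net outflow of sum zero. Hence deleting the boundary segments is a bijection between the diagrams of the surfaces $Q$ and those of $\calM'$. The two masses are the integrals of $V(b)$ and of $V(0)$ over the same diagrams. Apply Lemma \ref{lem:flows}(a) and let $h\to0$.
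\end{proof}

A cylinder bounded by two saddle connections of length $t$ has mass $t\int_0^\infty e^{-ty}dy=1$.

We call a saddle connection \emph{plain} if it has multiplicity one and is not a loop with angle $3\pi$ on one side. Collapsing a plain saddle connection creates no marked point.

\begin{proposition}\label{prop:first}
Oriented saddle connections have density $N+O(1)$. Those that are not plain have density $O(1)$. For fixed $p\ge2$, those of multiplicity at least $p$ have density $O(N^{(2-p)/4})$.
\end{proposition}

\begin{proof}
There are $N^2$ positions for the ends of a horizontal saddle connection, and $O(N)$ of them give a loop with angle $\pi$ or $3\pi$. Angle $\pi$ forces a cylinder, hence higher multiplicity. By Lemma \ref{lem:collapse} and \eqref{eq:Z}, every other position contributes $(1+O(1/g))/N$ in multiplicity one.

A family of $p\ge2$ homologous saddle connections cuts $X$ into cyclically arranged parts $Q_1,\dots,Q_p$, each with two boundary segments and two corners. Let $2\pi(N_i+1)$ be the total angle of $Q_i$ at its zeros and corners, with $N_1$ the largest. Put $M=\sum N_i=N-p$ and $q_i=N_i/M$. The parts with $N_i=0$ are cylinders, and no two of them are adjacent. So at least $p/2$ of the $N_i$ are positive, and $M\ge N/3$.

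Each of the $2p$ ends is linked to another one by a corner of some $Q_i$ with $i\ge2$. There are thus at most $(CN)^p\prod_{i\ge2}(N_i+1)^2$ positions for the family. The part $Q_i$ contains at most $N_i/2$ interior zeros. If each remaining zero is sent to $Q_i$ with probability $q_i$, every allowed assignment has probability at least $\prod q_i^{N_i/2}$. So there are at most $\prod q_i^{-N_i/2}$ assignments.

Each $Q_i$ has mass at most $CN_i!$. By Stirling's formula, multiplicity $p$ therefore has density at most
\[
\frac{(CN)^pM!}{N!}\sum_{N_2,\dots,N_p}\ \prod_{i\ge2}(N_i+1)^3q_i^{N_i/2}.
\]
Here $M!/N!\le(3/N)^p$ and $\sum_{1\le j\le M/2}(j+1)^3(j/M)^{j/2}=O(N^{-1/2})$. The density is thus at most $C^pN^{(2-p)/4}$, and we sum over $p$.
\end{proof}

In the next estimate it is essential that there is no term linear in $a$.

\begin{proposition}\label{prop:second}
Ordered pairs of disjoint, plain, oriented saddle connections with holonomies $v_1,v_2$ have density at most $N^2\big(\cosh a+O(e^a/N)\big)$, where $a=|v_1\wedge v_2|$.
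\end{proposition}

\begin{proof}
We may take $\gamma_1$ horizontal of length $t$ and $\gamma_2$ vertical of length $h$, with $th=a$. Fix one of the at most $N^2$ positions of $\gamma_1$. Collapsing it gives a space $\calM'$ with a merged upper sector $\alpha$ and a merged lower sector $\beta$. Repeat the proof of Lemma \ref{lem:collapse} with $\tau=\gamma_2$. The mass is at most
\[
I(\alpha,\beta)=\int V(t\One_\alpha-t\One_\beta),
\]
integrated over the diagrams of surfaces in $\calM'$ with a vertical saddle connection of length $h$. Here a sector stands for the horizontal side containing it. If $\gamma_2$ has an end in that sector, we sum over the two possible sides.

Let $\alpha'$ be the sector following $\beta$ counterclockwise, and $\beta'$ the sector following $\alpha$. Replacing $\omega$ by $-\omega$ and shifting all labels by one sector shows that $I(\alpha,\beta)=I(\alpha',\beta')$.

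By Lemma \ref{lem:collapse} and Proposition \ref{prop:first} for $\calM'$, the integral of $V(0)$ over all diagrams is $2N!\,(1+O(1/N))$. The diagrams in which $\gamma_2$ has an end in one of the four sectors contribute $O((N-1)!)$ to it. On those we use $V(t\One_\alpha-t\One_\beta)\le e^aV(0)$, and likewise for $\alpha',\beta'$.

On any other diagram, let $\phi$ be a supergradient of $\log V$ at $0$, so that $V(b)\le e^{\langle\phi,b\rangle}V(0)$. By Lemma \ref{lem:flows}(a), $\phi$ increases along a directed path by at most the cost of the path. So $z=\phi_\alpha-\phi_\beta$ and $z'=\phi_{\alpha'}-\phi_{\beta'}$ lie in $[-h,h]$. There are arcs of cost zero from $\beta'$ to $\alpha$ and from $\beta$ to $\alpha'$, so $z+z'\le0$. Consequently
\[
\tfrac12\big(V(t\One_\alpha-t\One_\beta)+V(t\One_{\alpha'}-t\One_{\beta'})\big)\le\tfrac12(e^{tz}+e^{-tz})V(0)\le V(0)\cosh a .
\]
Integrate, sum over the positions of $\gamma_1$, and divide by $Z(\calM)$.
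\end{proof}

\section{Clusters of short saddle connections}\label{sec:clusters}

All polygons below are immersed by translations. A rectangle is \emph{empty} if its interior contains no zero. A polygon with vertices at zeros is \emph{empty} if it contains no other zero. We write $(x,y)$ for holonomy and discard null sets without comment.

Slide the unit initial segment of a prong to the left and to the right until it hits zeros. The rectangle swept out is a \emph{frame}, and the three zeros on its boundary span a triangle. The sides of these $2N$ triangles are called \emph{edges}. They are exactly the saddle connections that join the vertical sides of an empty rectangle of height $1$. Sliding such a rectangle up and down as far as possible shows that an edge has one triangle above it and one below it. So the triangles glue to a branched cover of $X$. Their angles add up to $2\pi N$, so the degree is one and they triangulate $X$.

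This triangulation has a local description. The \emph{apex} of a Euclidean triangle without vertical sides is its vertex of middle abscissa. Call the triangle \emph{admissible} if its height is less than $1$ and its apex is its highest or lowest vertex. Its frame is then the circumscribed rectangle of height $1$ and the same width, with the apex on the top or the bottom side respectively. Its \emph{level} is the ordinate of the top of the frame. For an edge $e$, let $h_e$ be the level of the triangle above $e$ minus the level of the triangle below $e$. A complex of triangles is \emph{admissible} if its triangles are admissible and $h_e>0$ for all interior edges.

In an admissible complex, levels increase along upward vertical lines, and a vertex met by such a line is an apex lying at the level of its triangle. The analogous statement holds downwards. Hence:
\begin{equation}\label{eq:frame}
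\parbox{0.82\textwidth}{a vertical segment that starts inside a triangle and stays inside its frame meets no vertex as long as it stays in the complex.}
\end{equation}
So our triangulation is the only admissible one.

Let $G$ be its dual graph, directed upwards, with costs $h_e\in(0,1]$. The \emph{widths} $x_e=|x(e)|$ form a positive circulation on $G$. Let $\calF$ be the $\sigma$-algebra generated by the labelled triangulation, the directions of the arcs of $G$, and the imaginary parts of the edges. Admissibility does not depend on the widths. So, given $\calF$, the widths have density proportional to $e^{-A}$ on the whole cone of positive circulations.

For a set $U$ of triangles, let $a(U)$ be its area, $k(U)$ the number of its boundary edges, and $\Phi(U)$ their total width. The area of a triangle is the area between its lower sides and its level, minus the area between its upper sides and its level. Summing gives
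\begin{equation}\label{eq:area}
\Big|a(U)-\sum_{e\text{ interior to }U}x_eh_e\Big|\le\Phi(U),\qquad A=\sum_ex_eh_e .
\end{equation}

A \emph{pattern} consists of $m$ triangles and independent sides $e_1,\dots,e_r$ of them.

\begin{lemma}\label{lem:pattern}
Let $\mathcal P$ be the set of patterns satisfying given conditions on the labels and incidences of their triangles and on the homological relations among their sides. Then
\[
\EE\,\#\{\text{patterns in }\mathcal P\text{ with }x_{e_j}\le t_j\text{ for all }j\}\le\prod_j(5mt_j)\cdot\EE\,\#\mathcal P .
\]
\end{lemma}

\begin{proof}
Fix the $m$ prongs and the fans containing the other corners of their triangles. Let $\tau$ consist of the unit segments on these prongs and on the prongs bounding these fans. It has length at most $5m$ and contains the vertical sides of the frames. Changing horizontal lengths in the diagram of $\tau$ therefore preserves the frames and the pattern. Apply Lemma \ref{lem:flows}(b) given the diagram, and sum over the choices.
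\end{proof}

\begin{lemma}\label{lem:regular}
There is an absolute constant $C_1$ such that, with probability $1-O(N^{-10})$, the surface is \emph{regular} in the following sense: $N/2\le A\le2N$, and every edge has multiplicity at most $C_1$ and satisfies
\[
x_e\le N^{C_1},\qquad\min\{x_e,\ |y(e)|,\ 1-|y(e)|,\ h_e\}\ge N^{-C_1}.
\]
\end{lemma}

\begin{proof}
The bound on $A$ is a Gamma tail bound. After applying a diagonal matrix, an edge of width at least $R^2\ge100A$ gives an empty square of side $R$. As in \cite{MS}, its central subsquare of side $2\sqrt A$ is not embedded, which yields a cylinder of height at least $R/2$. So there is a saddle connection of length at most $2A/R$. For $A\le 2N$ and $R=N^7$ this has probability $O(N^{-10})$ by Proposition \ref{prop:first}.

If $h_e<1$, then $h_e$ equals $|y(\sigma)|$ or $\big||y(\sigma)|-1\big|$, where $\sigma$ is the saddle connection joining the two apexes. Hence all the other claims follow from Proposition \ref{prop:first} as well.
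\end{proof}

Fix a constant $\kappa\ge3$ and a threshold $\ep$. An edge is \emph{thin} if $x_e\le\ep$, and $S$ is the set of thin edges. Let $G^+$ be the undirected graph $G$ with one more link for each fan, joining the triangles of its two prongs. Its degree is at most $5$. The distance between two edges is the least distance in $G^+$ between triangles containing them. Link two thin edges if their distance is at most $\kappa$. The connected components of $S$ are called \emph{clusters}.

A saddle connection is a \emph{diagonal} if it is the diagonal of an empty axis-parallel rectangle. Every edge is a diagonal.

\begin{lemma}\label{lem:chain}
All thin edges in one fan, or in two adjacent fans, lie in one cluster. Every saddle connection with $|x|\le\ep$ and $|y|<1$ \emph{belongs} to a cluster: that cluster has edges in both of its end fans and contains it in its span. In particular, two such saddle connections meeting at an angle at most $\pi$ belong to the same cluster.
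\end{lemma}

\begin{proof}
The edges of a fan are found, in order, by pushing the vertical segment $[t-1,t]$ through the zero into the fan, for $0\le t\le1$. The distance travelled is the minimum of a nondecreasing and a nonincreasing function of $t$. So the thin edges form an initial and a final run, starting at the triangles of the two prongs. This gives the first claim.

Suppose that $\gamma$ has $|y|<1$ and is not an edge. If $\gamma$ is not a diagonal, grow a triangle on $\gamma$ towards a corner of its bounding rectangle until a zero is hit. This gives an empty triangle on $\gamma$ whose other sides are smaller in both coordinates. If $\gamma$ is a diagonal, extend its rectangle up and down until zeros are hit. The total height is less than $1$, and we get two empty triangles on $\gamma$.

In both cases $\gamma$ is the sum of two narrower saddle connections with $|y|<1$. They start and end in the end fans of $\gamma$, and they meet in adjacent fans. The second claim follows by induction on the width.
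\end{proof}

The \emph{vertical picture of size $R$} is the same construction with prongs of length $R$, where thin means $|x|\le R$. By invariance under diagonal matrices, our estimates apply to it with $\ep=R^2$. The \emph{horizontal picture of size $R$} is obtained by exchanging the roles of the axes.

\begin{lemma}\label{lem:cross}
For $L\le1$, the expected number of saddle connections of length at most $L$ that cross another such saddle connection is $O(NL^6+L^2)$.
\end{lemma}

\begin{proof}
Suppose that $\gamma'$ crosses $\gamma$. Grow a triangle on each side of $\gamma$, with its third vertex moving along $\gamma'$, until a zero is hit. This gives an empty convex quadrilateral with diagonal $\gamma$ and sides of length at most $2L$.

The sides of an empty triangle are disjoint, since two overlapping translates of a triangle have a vertex of one in the other. So they generate a primitive lattice in $H_1(X,\Sigma;\ZZ)$. If the quadrilateral has rank $2$, its four triangles therefore have equal areas, and it is a parallelogram.

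We first count parallelograms. Since $X$ is not a torus, some side $\sigma$ differs from the opposite side and so has multiplicity at least $2$. Rotate $\sigma$ to be horizontal. At most one empty parallelogram above $\sigma$ has a second side $(x,y)$ with $|x|<|\sigma|/2$, because otherwise a vertex of one would lie in the other. Mass is invariant under the shears fixing $\sigma$. So on average at most $4L/|\sigma|$ of these parallelograms have $|x|\le2L$. By Proposition \ref{prop:first}, the expected total is $O\big(\int_{|\sigma|\le2L}L/|\sigma|\big)=O(L^2)$.

Now suppose that the rank is $3$. By rotation invariance, the expected number of such $\gamma$ is $\pi/(2\theta)$ times the expected number within angle $\theta$ of the vertical. Use the vertical picture of size $3L$. A given saddle connection becomes an edge when it is rotated close enough to the vertical. By Fatou's lemma, as $\theta\to0$ it suffices to count edges of normalized width at most $9\theta L^2$ whose cluster has rank at least $3$.

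Explore such a cluster from $\gamma$. By \eqref{eq:rank}, within $3C_1+1$ edges we find either three independent edges including $\gamma$, or $C_1+1$ homologous edges. There are $O(N)$ patterns of the first kind. By Lemma \ref{lem:regular}, the expected number of patterns of the second kind is $O(1)$. Lemma \ref{lem:pattern} gives the bound $O(\theta NL^6+\theta L^2)$.
\end{proof}

\begin{proposition}\label{prop:variance}
Let $L^2=O(N^{-1/3})$, and let $B=-B$ be a Borel subset of the disk of radius $L$. Let $W$ count the unoriented plain saddle connections with holonomy in $B$ that cross no saddle connection of length at most $L$. Then $\EE\,(W-N|B|/2)^2=O(NL^2)$.
\end{proposition}

\begin{proof}
Put $\lambda=N|B|/2$. By Proposition \ref{prop:first} and Lemma \ref{lem:cross}, we have $\lambda-O(1)\le\EE W\le C\lambda$. By Proposition \ref{prop:second}, $\EE\,W(W-1)\le\lambda^2(1+O(L^4+1/N))=\lambda^2+O(\lambda)$.
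\end{proof}

\section{The expanding and the generic surfaces}\label{sec:generic}

\begin{proposition}\label{prop:cut}
With probability $1-O(N^{-10})$, every set $U$ that is connected in $G$ and has $1\le|U|\le N$ satisfies
\begin{equation}\label{eq:cut}
|U|\log\frac{3N}{|U|}+a(U)\le C\big(k(U)+\Phi(U)\big)\log N .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: closing a piece.} A \emph{piece} is a connected admissible complex with $m\le2N$ triangles and $k\ge2$ numbered free sides, whose interior vertices are a prescribed set of labelled zeros. Choose a spanning tree of its dual graph. The holonomies of the interior edges outside the tree and of $k-1$ free sides are $(m+k)/2$ integral coordinates. Every edge is a combination of them with coefficients $0,\pm1$. We claim that, for $\varphi\ge1$ and $\frac12\le\beta\le1$,
\begin{equation}\label{eq:piece}
\int e^{-\beta\cdot\mathrm{area}}\le N^{C(k+\varphi)}\beta^{-m/2}(m/2)!,
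\end{equation}
where the integral runs over all pieces whose free sides have total width at most $\varphi+1$.

Attach to each free side $f$ a cylinder with circumference vector $f$, area between $x_f$ and $x_f+1$, and one marked point on its far boundary. The parameters of each cylinder range over a set of measure $1$.

Next close the far boundaries in rounds. In each round, take a maximal collection of disjoint pairs of free sides whose sums have $|y|\le1$. Glue a triangle to each pair, which replaces the pair by its sum. The unpaired sides have $y$ of one sign, and all but one have $|y|>1/2$. Since all $y$ add up to zero, a fixed proportion of the sides is paired. After $O(\log k)$ rounds two opposite sides remain, and we glue them. The triangles are almost surely nondegenerate. The total width never increases, so the total area added is $O(k+\varphi\log N)$.

The result is a closed surface $Y$, possibly with marked points, with $N'=(m+3k-2)/2$. The $N'+1$ parameters of the piece and of the cylinders are integral period coordinates on $Y$. A vertical line needs length more than $1$ to cross a cylinder. So by \eqref{eq:frame}, the triangles of the piece belong to the admissible triangulation of $Y$. Thus $Y$ and a list of $k$ oriented edges determine the piece and the cylinders, and there are at most $N^{Ck}$ such lists. The surface $Y$ has at most $2k$ new vertices, so it lies in one of at most $N^{Ck}$ spaces $\calM'$. On each of them, $\int e^{-\beta A}d\mu\le C\beta^{-N'-1}N'!$. This proves \eqref{eq:piece}.

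\emph{Step 2: cuts with two connected sides.} Suppose that $X$ is regular and that $U$ and its complement are connected, with $|U|=m\le N$, $k(U)=k$ and $\Phi(U)\le\varphi$. Period coordinates on $X$ have the form $(v,z_1,z_2)$, where $v$ lists $k-1$ boundary holonomies and $(v,z_i)$ are coordinates on the two pieces.

Let $u$ range over a polydisk of radius $N^{-C_1-5}$ in $\CC^{k-1}$. By regularity, $(v+u,z_1)$ is still a piece, and its area and boundary width change by at most $1$. The map
\[
(v,z_1,z_2,u)\mapsto\big((v+u,z_1),(v,z_2)\big)
\]
is injective and preserves measure. So we may apply \eqref{eq:piece} to the two pieces separately, at the price of a factor $N^{Ck}$.

Put $q=m/2N\le\frac12$. The zeros on the cut can be labelled in at most $N^{Ck}$ ways. The two pieces have at most $m/4$ and $(2N-m)/4$ interior zeros. As in Proposition \ref{prop:first}, there are at most $q^{-m/4}(1-q)^{-(2N-m)/4}$ ways to distribute them. Take $\beta=9/10$ for $U$ and $\beta=1$ for its complement. By \eqref{eq:Z} and Stirling's formula,
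\[
\EE\Big[\One_{\rm regular}\sum_Ue^{a(U)/10}\Big]\le N^{C(k+\varphi)}\Big(\frac{10}9\Big)^{m/2}q^{m/4}\le N^{C(k+\varphi)}q^{m/8}.
\]
Markov's inequality and a union bound over the integers $m,k,\varphi$ give \eqref{eq:cut} for all such $U$.

\emph{Step 3: general connected sets.} Each component of the complement of $U$ has a connected complement. If one component has at least $N$ triangles, apply Step 2 to its complement. This set contains $U$, its boundary is part of that of $U$, and the left side of \eqref{eq:cut} is monotone. Otherwise, add the inequalities for all components. This gives $N\le C(k(U)+\Phi(U))\log N$, while the left side of \eqref{eq:cut} is at most $4N$.
\end{proof}

Fix $0<\eta\le1/20$ and put $\ell=N^{3\eta}$. From now on, constants may depend on $\eta$.

\begin{proposition}\label{prop:expanding}
If $\kappa$ is large enough in terms of $\eta$, then with probability $1-O(N^{-10})$ the surface is \emph{expanding}: it is regular, and every connected $U$ with $\kappa\le|U|\le N$ satisfies
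\[
\Phi(U)\ge N^{-2\eta}\big(|U|+a(U)\big).
\]
\end{proposition}

\begin{proof}
Call an edge narrow if $x_e\le N^{-\eta}$, and let $r$ be a large constant. There are at most $N^C$ connected sets of at most $\log N$ triangles with a marked set of sides, where $C$ is absolute. By Lemma \ref{lem:pattern}, with the required probability none of them has $r$ independent narrow sides.

The same lemma bounds the expected number of independent narrow $r$-tuples by $O(N^{(1-\eta)r})$. So, with the required probability, all narrow edges together have rank at most $N^{1-\eta/2}$.

On a regular surface, \eqref{eq:rank} bounds the size of a set of edges by $3C_1$ times its rank. A connected $U$ is covered by $O(1+|U|/\log N)$ connected sets of size at most $\log N$. So the number $k'$ of its narrow sides satisfies
\[
k'\log N\le C\min\big\{\log N+|U|,\ N^{1-\eta/2}\log N\big\}.
\]
Insert $k(U)\le k'+N^\eta\Phi(U)$ in \eqref{eq:cut}. For $\kappa$ and $N$ large, the term with $k'$ is at most $\frac12|U|\log(3N/|U|)$. To see this, use the first bound when $|U|\le N^{1-\eta/4}$ and the second bound otherwise. The claim follows.
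\end{proof}

We fix such a $\kappa$ in the definition of clusters, and assume that $\ep=O(N^{-1/3})$. Let $G_S$ be $G$ without its thin edges.

\begin{lemma}\label{lem:paths}
Let $X$ be expanding.
\begin{enumerate}
\item[(a)] The members of a minimal dependent set of thin edges are at distance at most $\kappa$ from each other.
\item[(b)] Suppose that, in $G_S$, at least $\kappa$ vertices can be reached from $\alpha$, and $\beta$ can be reached from at least $\kappa$ vertices. Then a directed path in $G_S$ of cost at most $\ell$ leads from $\alpha$ to $\beta$.
\end{enumerate}
In particular, whenever $G_S$ has a directed path between two vertices, it has one of cost at most $\ell$.
\end{lemma}

\begin{proof}
(a) Such a set is the boundary of a connected $U$ with $|U|\le N$. Since $\Phi(U)\le3\ep|U|$, we must have $|U|<\kappa$.

(b) Let $U_t$ be the set reached from $\alpha$ at cost at most $t$. Let $d_e$ be the least cost of reaching the tail of $e$, and put
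\[
F(t)=\sum_{e\notin S}x_e\min\{h_e,(t-d_e)_+\}\le A .
\]
Suppose that $t\ge\kappa$ and $|U_t|\le N$. Then $|U_t|\ge\kappa$. The edges leaving $U_t$ have total width $\Phi(U_t)/2$, and the thin ones contribute at most $3\ep|U_t|\le\Phi(U_t)/4$. Hence $F'(t)\ge\Phi(U_t)/4$ for almost every such $t$. By \eqref{eq:area},
\[
1+F(t)\le|U_t|+a(U_t)+2\Phi(U_t)\le3N^{2\eta}\Phi(U_t).
\]
So $\log(1+F)$ grows at rate at least $N^{-2\eta}/12$. Therefore $|U_t|>N$ for some $t=O(N^{2\eta}\log N)$. The same holds backwards from $\beta$. The two sets meet, since $G$ has $2N$ vertices.
\end{proof}

\begin{definition}
An expanding surface is \emph{generic} if all edges of width at most $3\kappa\ep$ are plain, and no three independent ones are within distance $4\kappa$ of each other.
\end{definition}

By Proposition \ref{prop:first} and Lemma \ref{lem:pattern},
\begin{equation}\label{eq:generic}
\PP(\text{not generic})=O(N\ep^3+\ep+N^{-10}),\qquad\EE|S|=O(N\ep).
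\end{equation}
By the same lemma, the expected number of clusters of rank two is $O(N\ep^2)$.

\section{Simultaneous resampling}\label{sec:resampling}

Let $\calG$ be generated by $\calF$ and $S$. Let $\bar S$ be the set of edges in the span of $S$. Let $P$ be the polytope of all assignments of positive widths to $\bar S$ that respect the homological relations and make exactly the edges of $S$ thin.

\begin{proposition}\label{prop:resample}
Consider an atom of $\calG$ that contains a generic surface.
\begin{enumerate}
\item[(a)] Each cluster has rank one or two, and the span of $S$ is the direct sum of their spans. Each edge of $\bar S$ lies in the span of one cluster and has width at most $2\ep$. The polytope $P$ is a product over the clusters, with factors as in \eqref{eq:cheeger}.
\item[(b)] Choose $J$ clusters, depending only on the atom. Condition on the atom, on the widths in the other clusters, and on $A$. On average over the atom, the law of the widths in the chosen clusters is within total variation distance $O(\ep\ell\sqrt J)$ of the uniform law on the product of their factors.
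\end{enumerate}
\end{proposition}

\begin{proof}
(a) By \eqref{eq:rank} and genericity, a cluster has at most three edges and rank at most two. The sum is direct by Lemma \ref{lem:paths}(a).

Let $f\notin S$ lie on no directed cycle of $G_S$. By Lemma \ref{lem:paths}(b), after possibly reversing all arcs, the set $U$ reachable from the head of $f$ has fewer than $\kappa$ vertices. The edge $f$ enters $U$, and all edges leaving $U$ are thin. By conservation of flow, $x_f\le3\kappa\ep$ and at least two edges leave $U$. Two of them, $e_1$ and $e_2$, lie in one cluster, and genericity forces $f=\pm e_1\pm e_2$.

Conversely, a circulation vanishing on $S$ vanishes on $\bar S$. So $\bar S$ is exactly the set of edges on no directed cycle of $G_S$.

By \eqref{eq:rank}, the span of a cluster of rank two contains at most one edge besides a thin basis. Its width is the sum or the difference of the two basic widths. This gives the description of $P$.

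(b) Let $u$ list the basic widths of the chosen clusters, and let $\nu$ be the uniform law. With the other clusters fixed, $(u,A)$ has a density $f(u,A)e^{-A}$ with respect to $\nu\otimes dA$. Here $f$ is proportional to the volume of the corresponding slice of the atom.

Changing $u$ to $u'$ changes the flow on $\bar S$ by $O(|u-u'|_1)$. Since the relations are respected, the resulting imbalances have sum zero in each strongly connected component of $G_S$. By Lemma \ref{lem:paths}, we can cancel them by adding a nonnegative flow in $G_S$ of cost $O(\ell|u-u'|_1)$.

The graph $G_S$ has a directed cycle, because $\bar S$ contributes only $O(N\ep)$ to $A$. Adding flow on this cycle, we can make the area increase by exactly $C\ell|u-u'|_1$. Widths outside $\bar S$ only grow, so this translation maps one slice into another. Hence
\[
f\big(u',A+C\ell|u-u'|_1\big)\ge f(u,A).
\]

This inequality survives convolution in $A$. We may therefore assume that $f$ is smooth in $A$, and pass to the limit at the end. It gives $|\nabla_uf|\le C\ell\sqrt J\,\partial_Af$. By \eqref{eq:cheeger} and integration by parts,
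\[
\iint\Big|f-\int f\,d\nu\Big|e^{-A}\,d\nu\,dA\le C\ep\ell\sqrt J\iint(\partial_Af)\,e^{-A}\,d\nu\,dA=C\ep\ell\sqrt J.\qedhere
\]
\end{proof}

To \emph{resample} the chosen clusters means to draw a new surface from the conditional law in (b). On other atoms we do nothing. Resampling preserves $\PP$, the area and the connected component. It keeps the ends of every thin edge in their quadrants.

\section{The length spectrum}\label{sec:spectrum}

We now prove Theorem \ref{thm:main}(a) and (b). Put
\[
s=T/N^{1/3},\qquad\ep=L^2=sN^{-1/3},\qquad r=T\sqrt A/N .
\]
We may assume that $s$ is small. Then $N\ep^3=s^3$ and $T^2=sN\ep$. The process $\Lambda_T$ records the lengths up to $r$, and $r^2=sL^2A/N$.

We use two pictures. The \emph{first} is the vertical picture of size $5L$, and the \emph{second} is the horizontal picture of size $L$. Call a surface \emph{good} if:
\begin{itemize}
\item it is generic in both pictures;
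\item all saddle connections of length at most $20L$ are plain and pairwise disjoint;
\item no saddle connection is a side of two empty triangles with sides of length at most $20L$.
\end{itemize}
If the second condition holds and the third fails, the two triangles have at least four distinct sides. By \eqref{eq:rank} and Lemma \ref{lem:chain}, the vertical picture of size $21L$ then has a cluster of rank at least three. So \eqref{eq:generic}, Proposition \ref{prop:first} and Lemma \ref{lem:cross} show that a surface is good with probability $1-O(s)$.

\begin{lemma}\label{lem:good}
On a good surface the following hold.
\begin{enumerate}
\item[(i)] The thin edges of the first picture are the diagonals with $|x|,|y|<5L$. The edges of the second picture with $|y|\le2L$ are the diagonals with $|x|<L$ and $|y|\le2L$.
\item[(ii)] Two diagonals with $|x|,|y|<L$ that meet at an angle less than $\pi$ span an empty triangle. Every saddle connection of length less than $L$ is a diagonal or the third side of such a triangle.
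\end{enumerate}
\end{lemma}

\begin{proof}
By the proof of Lemma \ref{lem:chain}, a diagonal in one of these ranges that is not an edge is a side of two small empty triangles. This gives (i).

By the same proof, a non-diagonal is a side of an empty triangle whose other sides are smaller in both coordinates. Those sides are diagonals, since otherwise one of them would lie in a second triangle. Finally, if a corner of angle less than $\pi$ does not span an empty triangle, then the zeros visible in it divide it into at least two adjacent empty triangles with sides of length at most $4L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Take $\eta=\min\{\delta/3,1/20\}$, so that $\ell=O(1/s)$. Let $X$ have law $\PP$. Resample all clusters of the first picture to get $X'$. Then resample all clusters of the second picture to get $X''$. All three surfaces have law $\PP$, so all are good with probability $1-O(s)$.

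By Proposition \ref{prop:resample}(b), we can couple the new widths with uniform ones in both steps, with failure probability
\[
O\big(s+\ep\ell\sqrt{N\ep}\big)=O(s+\ell s^{3/2})=O(\sqrt s).
\]
It remains to analyse this ideal model, given a good $X$. Below, $S$ and the word ``cluster'' refer to the first picture of $X$.

The first step draws the real parts of the clusters independently. By Lemma \ref{lem:good}(i), the thin edges of the second picture of $X'$ are the members of $S$ with $|x|,|y|<L$. The edges in their span have $|y|\le2L$, so they are the members of $S$ in that span with $|x|<L$.

The spans of the clusters form a direct sum. Hence the polytope of the second step is again a product over the clusters. Each factor is determined by $X$ and the new real parts in that cluster. So the final holonomies in different clusters are independent.

Two members of $S$ can meet at an angle less than $\pi$ only if they lie in equal or adjacent fans, hence in the same cluster. The angle is determined by their quadrants and holonomies. So, by Lemma \ref{lem:good}(ii), the lengths up to $r$ on $X''$ are a union of contributions of the clusters, each determined by $X$ and the final holonomies in that cluster.

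\emph{Clusters of rank one.} Only those with $|y|<L$ can contribute. Let $K$ be their number. Each behaves like a uniform point $(|x|,|y|)$ of $[0,5L]\times[0,L]$. It has length at most $r$ with probability $q=\pi r^2/(20L^2)=O(s)$, and its length then has law $2t\,dt/r^2$.

Let $M$ be the number of clusters of rank two. By \eqref{eq:rank}, at most three saddle connections belong to each of them. Apply Proposition \ref{prop:variance} to $B=[-5L,5L]\times[-L,L]$, with $6L$ in place of $L$. Then $|K-W|\le3M$, so
\[
\EE\,\One_{\rm good}|K-10N\ep|=O\big(\sqrt{N\ep}+N\ep^2\big)=O\big(\sqrt{N\ep}\big).
\]
With $\lambda=\pi T^2/2$ we have
\[
Kq=\lambda\cdot\frac K{10N\ep}\cdot\frac AN .
\]
By \eqref{eq:binomial}, the rescaled lengths from these clusters are, on average over $X$, within distance $O(s+T/\sqrt{N\ep})=O(\sqrt s)$ of $\Pi_T$.

\emph{Clusters of rank two.} In the $i$-th such cluster, choose a basis among the members that are thin in the second picture. Let $v_i,w_i$ be its final holonomies. If the basis has fewer than two elements, complete it by independent uniform vectors in $[-L,L]^2$. The pairs $(v_i,w_i)$ are independent and have densities $O(L^{-4})$.

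When $X''$ is good, \eqref{eq:rank} shows that the cluster contributes a subset of $\{|v_i|,|w_i|,|v_i\pm w_i|\}$ for one sign. In the ideal model, we discard any contribution that is not of this form. These contributions are independent of the clusters of rank one. By Lemma \ref{lem:hide}, adding them costs on average
\[
O\big((\EE M/T)^{1/2}\big)=O\big((N\ep^2/T)^{1/2}\big)=O(\sqrt s).
\]

We have shown that the law of $\Lambda_T(X'')$ given $X$ is, on average, within $O(\sqrt s)$ of $\Pi_T$. Since $X''$ has law $\PP$, this proves (a).
\end{proof}

The factor $\ell$ was harmful only for the clusters of rank one. For zeros of bounded order, these can be resampled exactly by the local surgery of \cite[Section 8]{EMZ}, which is also the one used in \cite{MRR}.

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Take $\eta=1/20$ and $\kappa\ge2m_*+2$. Then all thin edges at one zero lie in one cluster. Loops have $O(N)$ positions and so have density $O(1)$. We may therefore require that good surfaces have no loop of length at most $20L$.

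Construct $X'$ and $X''$ as before, but resample only the clusters of rank two in each picture. The coupling now fails with probability $O(s+\ep\ell\sqrt{N\ep^2})=O(s)$.

Put $L_0=L/100$; we may assume $r<L_0$. Let $\gamma$ have length less than $L_0$ and join distinct zeros $z,z'$, where $z$ has the smaller label. Call $\gamma$ \emph{isolated} if it lies in an embedded disk with no other zeros that $\int_z\omega$ maps properly onto the disk of radius $3L_0$ about $0$. This holds whenever no other saddle connection of length less than $L$ shares a zero with $\gamma$.

The critical value at $z'$ can be moved throughout the punctured disk of radius $L_0$ by a surgery inside this disk. The surgery changes one relative period and preserves $A$. It neither creates nor destroys any other saddle connection of length less than $L_0$.

On a good surface, an isolated $\gamma$ is at distance more than $20L_0$ from every other saddle connection of length less than $L_0$. Otherwise four zeros would be connected by saddle connections of length less than $L$, giving a cluster of rank at least three. So the disks are disjoint, and the surgeries do not change which saddle connections are isolated.

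The surfaces obtained from a good one by these surgeries thus form an equivalence class. The conditional law of $\PP$ on the class makes the holonomies of the isolated saddle connections independent and uniform in the disk of radius $L_0$. Resample $X''$ in its class, if it lies in one, to get $X'''$. This surface again has law $\PP$.

By Lemma \ref{lem:good}(ii), a non-isolated saddle connection of length less than $L_0$ on $X''$ lies in the span of two thin edges of the second picture that share a zero. These two edges lie in a cluster of rank two in both pictures, so both of their coordinates were resampled. Hence, in the ideal model and given $X$, the non-isolated lengths up to $r$ satisfy the hypothesis on $\xi$ in Lemma \ref{lem:hide}, with the same $M$ as before.

By Proposition \ref{prop:variance}, the number of isolated saddle connections is $\pi NL_0^2/2+O(\sqrt{N\ep})$ in mean on the good event. By \eqref{eq:binomial}, given $X$, $X'$ and $X''$, the rescaled isolated lengths on $X'''$ are on average within $O(\sqrt s)$ of $\Pi_T$. We may thus replace them by an independent copy of $\Pi_T$. Lemma \ref{lem:hide} again costs $O(\sqrt s)$, which proves (b).
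\end{proof}

\section{Beyond the threshold}\label{sec:lower}

\begin{proof}[Proof of Theorem \ref{thm:main}(c)]
Take $\eta=1/20$ and $\ep=\min\{T^2/(16N),N^{-1/3}\}$. Let $Y_\ep$ count the edges whose two triangles form a strictly convex quadrilateral of rank three with all five edges thin.

We claim that $\EE Y_\ep\ge cN\ep^3$. Condition as in the proof of Lemma \ref{lem:pattern} and apply Lemma \ref{lem:flows}(c). Convexity is invariant under horizontal scaling, so
\[
\ep^{-3}\EE Y_\ep\ge c\,\liminf_{t\to0}t^{-3}\EE Y_t .
\]

Consider chains of three consecutive upward vertical saddle connections, with lengths in $[\frac15,\frac14]$ and with angle $\pi$ on the right at both inner vertices. A position for such a chain consists of one of $N$ choices at each of the four vertices. For all but $O(N^3)$ positions, any two choices are at different zeros or more than $20\pi$ apart. Restrict to these positions, and to surfaces on which the chain is nonseparating and there is no other vertical saddle connection. By Lemma \ref{lem:collapse}, rotated by $\pi/2$, and by \eqref{eq:Z}, these chains have density $(1+o(1))N$.

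Now perturb the real parts so that the four abscissae are $0,-t_1,-t_2,t_3$, with $(t_1,t_2,t_3)/t$ in a small fixed ball about $(\frac12,\frac12,0)$. For almost every such surface and all small $t$, the chain and its chord bound an empty convex quadrilateral. Each of the four sides is an edge: its vertical strip is free of the other vertices in at least one direction, and no further zero lies on the limiting vertical segments. So the quadrilateral is counted by $Y_t$. Fatou's lemma gives $\liminf t^{-3}\EE Y_t\ge cN$, which proves the claim.

By Lemma \ref{lem:pattern}, the expected number of pairs of such quadrilaterals with total rank six is $O(N^2\ep^6)$. On an expanding surface, Lemma \ref{lem:paths}(a) shows that any other pair is at bounded distance, so there are $O(Y_\ep)$ other pairs. Since $N\ep^3\le1$,
\[
\EE\,\One_{\rm expanding}Y_\ep^2=O(N\ep^3).
\]
We also have $Y_\ep\le3N$ and $N\ep^3\ge cN^{-2}$. So the non-expanding surfaces contribute a negligible part of $\EE Y_\ep$. By the Cauchy--Schwarz inequality, the surface is expanding and has $Y_\ep>0$ with probability at least $cN\ep^3$.

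Apply this in the vertical picture of size $\sqrt\ep$. On that event, the sides and diagonals of a quadrilateral are six distinct saddle connections of rescaled length at most $N\sqrt{8\ep/A}\le T$. Their Cayley--Menger determinant vanishes. Almost surely, no six distinct points of $\Pi_T$ satisfy this nonzero polynomial equation. Hence
\[
\dtv(\Lambda_T,\Pi_T)\ge cN\ep^3\ge c'\min\{1,T^6/g^2\}.\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{thm:holonomy} and \ref{thm:components}}\label{sec:variations}

For the upper bound in Theorem \ref{thm:holonomy}, repeat the proof of Theorem \ref{thm:main}(a) with
\[
s=T/N^{1/4},\qquad\ep=sN^{-1/2},\qquad\eta=1/20 .
\]
Again $T^2=sN\ep$, and surfaces are good with probability $1-O(s)$. The coupling error is $O(s+\ell N^{-1/4}s^{3/2})=O(s)$. Since $\EE M=O(N\ep^2)=O(s^2)$, we may assume that there is no cluster of rank two.

Resampling preserves the sign of the slope of each thin edge. Apply Proposition \ref{prop:variance} and \eqref{eq:binomial} separately to the two signs. Given $X$, this yields independent Poisson processes on the two quarter-disks, with average error $O(\sqrt s)$.

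For the lower bound, follow Section \ref{sec:lower} with $\ep=\min\{T^2/(16N),N^{-1/2}\}$, counting triangles with three thin sides. Chains of two vertical saddle connections have $(1+o(1))N^3$ admissible positions and hence density $(1+o(1))N$. Moving the middle vertex to the left produces such a triangle. So the expected number of triangles is at least $cN\ep^2$, and its second moment on expanding surfaces is $O(N\ep^2)$. With probability at least $cN\ep^2$, one point of $\vec\Lambda_T$ is therefore the sum of two others. This has probability zero for $\vec\Pi_T$, and Theorem \ref{thm:holonomy} follows.

Finally, in each upper bound we estimated the average over $X$ of the distance between the Poisson law and the conditional law, given $X$, of the spectrum of the final surface. The final surface lies in the component of $X$, and each resampling preserves the restriction of $\PP$ to that component. So the bounds hold on any component after division by its probability.

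A stratum has at most two non-hyperelliptic components. When there are two, the ratio of their volumes tends to $1$ as $g\to\infty$ \cite{CMSZ}. The relative volume of a hyperelliptic component tends to $0$; see \cite{EZ} and \eqref{eq:Z}. Thus each non-hyperelliptic component has probability at least $1/3$ for large $g$. This proves Theorem \ref{thm:components}.

\begin{thebibliography}{CMSZ20}

\bibitem[Agg19]{Agg19} A.~Aggarwal, \emph{Large genus asymptotics for Siegel--Veech constants}, Geom. Funct. Anal. 29 (2019).

\bibitem[Agg20]{Agg20} A.~Aggarwal, \emph{Large genus asymptotics for volumes of strata of abelian differentials}, with an appendix by A.~Zorich, J. Amer. Math. Soc. 33 (2020).

\bibitem[ACM19]{ACM} J.~Athreya, Y.~Cheung and H.~Masur, \emph{Siegel--Veech transforms are in $L^2$}, J. Mod. Dyn. 14 (2019).

\bibitem[BHJ92]{BHJ} A.~Barbour, L.~Holst and S.~Janson, \emph{Poisson approximation}, Oxford University Press, 1992.

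\bibitem[BH97]{BH} S.~Bobkov and C.~Houdr\'e, \emph{Isoperimetric constants for product probability measures}, Ann. Probab. 25 (1997).

\bibitem[BRV25]{BRV} L.~Bowen, K.~Rafi and H.~Vallejos, \emph{Benjamini--Schramm limits of high genus translation surfaces}, arXiv:2501.03474.

\bibitem[BCL25]{BCL} T.~Budzinski, G.~Chapuy and B.~Louf, \emph{Distances and isoperimetric inequalities in random triangulations of high genus}, Ann. Probab. (2025).

\bibitem[CM26]{CM} R.~Cao and A.~Martinez de la Rosa, \emph{Clusters of zeros on random translation surfaces of large genus}, arXiv:2612.37757.

\bibitem[CMSZ20]{CMSZ} D.~Chen, M.~M\"oller, A.~Sauvaget and D.~Zagier, \emph{Masur--Veech volumes and intersection theory on moduli spaces of Abelian differentials}, Invent. Math. 222 (2020).

\bibitem[EMZ03]{EMZ} A.~Eskin, H.~Masur and A.~Zorich, \emph{Moduli spaces of Abelian differentials: the principal boundary, counting problems, and the Siegel--Veech constants}, Publ. Math. IH\'ES 97 (2003).

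\bibitem[EZ15]{EZ} A.~Eskin and A.~Zorich, \emph{Volumes of strata of Abelian differentials and Siegel--Veech constants in large genera}, Arnold Math. J. 1 (2015).

\bibitem[FS26]{FS} K.~Fu and A.~Sanchez, \emph{Point processes and gap statistics for translation surfaces}, arXiv:2610.17277.

\bibitem[Gu\'e16]{Gue} F.~Gu\'eritaud, \emph{Veering triangulations and Cannon--Thurston maps}, J. Topol. 9 (2016).

\bibitem[LP18]{LP} G.~Last and M.~Penrose, \emph{Lectures on the Poisson process}, Cambridge University Press, 2018.

\bibitem[MRR24]{MRR} H.~Masur, K.~Rafi and A.~Randecker, \emph{Lengths of saddle connections on random translation surfaces of large genus}, arXiv:2412.08727.

\bibitem[MS91]{MS} H.~Masur and J.~Smillie, \emph{Hausdorff dimension of sets of nonergodic measured foliations}, Ann. of Math. 134 (1991).

\bibitem[MW14]{MW} Y.~Minsky and B.~Weiss, \emph{Cohomology classes represented by measured foliations, and Mahler's question for interval exchanges}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

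\bibitem[Mir13]{Mir} M.~Mirzakhani, \emph{Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. 94 (2013).

\bibitem[MP19]{MP} M.~Mirzakhani and B.~Petri, \emph{Lengths of closed geodesics on random surfaces of large genus}, Comment. Math. Helv. 94 (2019).

\bibitem[Pr\'e73]{Pre} A.~Pr\'ekopa, \emph{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) 34 (1973).

\bibitem[Ran25]{Ran} A.~Randecker, \emph{Large-genus asymptotics of saddle connection Siegel--Veech constants}, arXiv:2505.23711.

\bibitem[Vee82]{Veech} W.~Veech, \emph{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. 115 (1982).

\bibitem[Zha25]{Zhang} S.~Zhang, \emph{Distribution of lengths of closed saddle connections on moduli space of large genus translation surfaces}, arXiv:2511.12595.

\end{thebibliography}

\end{document}
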